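\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
{\theoremstyle{definition}\newtheorem{defin}[theorem]{Definition}}
{\theoremstyle{remark}\newtheorem{example}[theorem]{Example}}

\newcommand{\Cbb}{\mathbb C}
\newcommand{\Zbb}{\mathbb Z}
\newcommand{\Pbb}{\mathbb P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\tU}{\widetilde U}
\newcommand{\tS}{\widetilde S}
\newcommand{\tE}{\widetilde E}
\newcommand{\FOP}{\chi^{\mathrm{FOP}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Grass}{Grass}

\title[Integral Euler classes and Nash bundles]{An algebraic construction of the
integral Euler classes of Fukaya, Ono and Parker}
\author{Claude}
\date{Autonomous unpublished manuscript}

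\begin{document}

\begin{abstract}
We prove that the integral Euler classes of a holomorphic orbifold bundle,
defined by normally polynomial perturbations, are direct images of top Chern
classes of Nash bundles. We also show that these Chern classes define
deformation invariant virtual classes, in Chow groups with integer
coefficients, for every quasi-projective Deligne--Mumford stack with a perfect
obstruction theory in characteristic zero.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

The virtual classes of Li--Tian \cite{LT} and Behrend--Fantechi \cite{BF} have
rational coefficients, because the points of a moduli space have automorphisms.
Fukaya and Ono \cite{FO} proposed a way to obtain integers. Let $s$ be a section,
with compact zero set, of a complex vector bundle $\cE$ on an almost complex
orbifold $\cU$. One perturbs $s$ to a generic section that is complex polynomial
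in the directions normal to the fixed loci, and keeps only the zeros whose
stabilizer is a given group $\Gamma$.

Parker \cite{P} found the appropriate notion of genericity, in terms of Whitney
stratifications. Bai and Xu \cite{BX} carried out the construction in full, and
obtained classes
$$\FOP_\Gamma(\cU,\cE,s)\in H_*(U;\Zbb)$$
in the homology of the coarse space $U$. The method gives integer-valued
Gromov--Witten type invariants, and it underlies the work on the Arnold conjecture
over the integers in \cite{BX2} and \cite{Rez}.

The perturbations are built with metrics and cut-off functions, even when $\cU$,
$\cE$ and $s$ are algebraic. This raises two questions which, to our knowledge,
have remained open. Are the classes $\FOP_\Gamma$ then represented by algebraic
cycles with integer coefficients? Can they be constructed from a perfect
obstruction theory, as the rational virtual class is? We answer both in the
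affirmative.

Let $U_\Gamma\subset U$ be the locus with stabilizer $\Gamma$. The invariant parts
of the fibres of $\cE$ form a vector bundle on $U_\Gamma$. The sheaf of invariant
sections of $\cE$ determines a Nash modification $\nu:\tU_\Gamma\to U$ of the
closure of $U_\Gamma$. On it, this bundle extends to a vector bundle $\tE$, and
$s$ extends to a section $\tilde s$.

\begin{theorem}\label{main}
Let $\cU$ be an effective complex orbifold, $\cE$ a holomorphic vector bundle on
$\cU$, and $s$ a holomorphic section with compact zero set. For every finite
group $\Gamma$,
$$\FOP_\Gamma(\cU,\cE,s)=\nu_*\bigl(e(\tE,\tilde s)\cap[\tU_\Gamma]\bigr)
\quad\text{in }H_*(U;\Zbb),$$
where $e(\tE,\tilde s)$ is the Euler class localized by $\tilde s$. In particular,
if the data are algebraic, $\FOP_\Gamma$ is the class of an algebraic cycle with
integer coefficients supported on the zero set of $s$.
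\end{theorem}

A moduli stack is rarely given as the zero locus of a section. The right-hand
side makes sense nevertheless.

\begin{theorem}\label{virtual}
Let $\cX$ be a quasi-projective Deligne--Mumford stack over an algebraically
closed field of characteristic zero, with coarse space $X$. A perfect obstruction
theory on $\cX$ determines classes $[\cX]_\Gamma\in A_*(X)$ in the Chow group with
integer coefficients, with the following properties.
\begin{enumerate}
\item On the open set where the stabilizers are trivial, $[\cX]_{\{1\}}$ restricts
to the virtual class of Behrend and Fantechi.
\item Suppose instead that $\cX$ has a perfect obstruction theory relative to a
smooth affine variety $B$. Then the classes $[\cX_b]_\Gamma$, $b\in B$, are the
Gysin restrictions of a single class in $A_*(X)$.
\item If $X$ is projective over $\Cbb$, then the homology class of $[\cX]_\Gamma$
maps to the class $\FOP_\Gamma$ of the smooth global chart associated with the
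obstruction theory in \S\ref{chart}.
\end{enumerate}
\end{theorem}

The theorem applies to the stack of stable maps, of any genus, to a smooth
projective variety $Y$; see \cite{B} for the obstruction theory, and \cite{FP},
\cite[Appendix A]{GP} for projectivity. Evaluation at the $n$ marked points then
gives classes in the integral Chow group of $Y^n$, whose homology classes are
locally constant in smooth projective complex families. The chart in (3) comes
from the algebraic obstruction theory. We do not compare it with the charts that
symplectic geometers construct by thickening the Cauchy--Riemann equation.

Several ingredients are classical. The modification of a coherent sheaf goes back
to Rossi \cite{R}, and Chern classes were defined through it by MacPherson
\cite{M} and Schwartz \cite{S}. Lifting stratified sections to a Nash bundle is
the method by which Brasselet and Schwartz \cite{BS} compared radial frames with
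MacPherson's classes. Modifications of other sheaves on spaces of maps define
the rational reduced invariants of \cite{CMMP}. Abouzaid and Bai \cite{AB} obtain
integral invariants of derived orbifolds by a different procedure, based on
resolution of singularities.

In Section \ref{nash} we define the Nash class of a section and show that
\begin{itemize}
\item it commutes with specialization in smooth families;
\item it is the limit of the zeros in $U_\Gamma$ of a generic algebraic
perturbation, when there are enough perturbations;
\item it is unchanged when one adds variables together with equations that
eliminate them.
\end{itemize}
In Section \ref{obstruction} we deduce that it depends only on the obstruction
theory. In Section \ref{fop} we compare it with $\FOP_\Gamma$.

\section{The Nash class of a section}\label{nash}

In this section and the next, the ground field $k$ is algebraically closed of
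characteristic zero. A \emph{stack} is a separated Deligne--Mumford stack of
finite type over $k$ whose coarse space is a scheme. We use the Gysin maps and
localized top Chern classes of \cite[Chapter 6 and \S14.1]{F}.

\subsection{}\label{construction}
The coarse space of a stack $\cU$ is denoted by $\pi:\cU\to U$, and similarly for
other letters. The functor $\pi_*$ is exact on quasi-coherent sheaves and commutes
with base change. In particular, the coarse space of a closed substack is a closed
subscheme of $U$.

Let $\cU$ be smooth, and let $\cE$ be a vector bundle on it. \'Etale locally on
$U$, the pair $(\cU,\cE)$ is a linear quotient $[V/G]$, with $G$ finite, together
with the bundle given by a representation $W$ of $G$ \cite{L}. Hence the points
whose stabilizer is isomorphic to $\Gamma$ form a smooth locally closed subscheme
$U_\Gamma\subset U$. The spaces $\cE_x^{G_x}$, where $G_x$ is the stabilizer of $x$,
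form a vector bundle $E_\Gamma$ on $U_\Gamma$. Dimensions and ranks may vary from
one component to another.

Evaluation is a surjection $(\pi_*\cE)|_{U_\Gamma}\to E_\Gamma$. It embeds
$U_\Gamma$ in the Grassmannian $\Grass(\pi_*\cE)$ of locally free quotients of all
ranks. Let $\tU_\Gamma$ be the reduced closure of the image, and let $\tE$ be the
tautological quotient on it. The projection $\nu:\tU_\Gamma\to U$ is proper, and
it is an isomorphism over $U_\Gamma$.

A section $s$ of $\cE$ is a section of $\pi_*\cE$, so it gives a section
$\tilde s$ of $\tE$. We have
\begin{equation}\label{zeros}
\tilde s(y)=0\quad\Longrightarrow\quad s(\nu(y))=0 .
\end{equation}
Indeed, let $q_1,\dots,q_m$ be local generators of $\pi_*\cE$. A point $y$ is a
pair $(x,K)$, where $K$ is the kernel of $k^m\to\tE_y$. The condition that
$\sum a_iq_i(x)=0$ in $\cE_x$ for all $a\in K$ is closed. It holds over $U_\Gamma$,
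hence on all of $\tU_\Gamma$. Finally, if $s=\sum f_iq_i$, then $\tilde s(y)=0$
means that $(f_i(x))_i\in K$.

\begin{defin}
Let $\cX\subset\cU$ be the zero locus of $s$. The \emph{Nash class}
$$[\cU,\cE,s]_\Gamma\in A_*(X)$$
is the image under $\nu_*$ of the top Chern class of $\tE$, localized by
$\tilde s$ and applied to the fundamental cycle $[\tU_\Gamma]$.
\end{defin}

\begin{example}
Let $\cU=[\mathbb A^1/\mu_r]$, and let $\cE$ be the line bundle whose module of
sections is $x^ak[x^r]$, where $0<a<r$. Take $s=x^{a+rm}$. The virtual class has
degree $m+a/r$. For the trivial group, $\tU_\Gamma=\Spec k[x^r]$ and $\tE$ is
generated by $x^a$, so the Nash class has degree $m$. Note that $\cX$ itself has
no point with trivial stabilizer. For $\Gamma=\mu_r$ the Nash class has degree $1$.
\end{example}

\subsection{}
The following three statements are all that we need about Nash classes.

\begin{lemma}\label{basechange}
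\emph{(a)} If $U'\to U$ is smooth and $\cU'=\cU\times_UU'$, then the Nash class of
the pulled back section is the flat pull-back of $[\cU,\cE,s]_\Gamma$.

\emph{(b)} If $\cU\to B$ is a smooth morphism to a smooth variety and $b\in B$,
then
$$b^![\cU,\cE,s]_\Gamma=[\cU_b,\cE_b,s_b]_\Gamma .$$
\end{lemma}

\begin{proof}
Part (a) holds because $\pi_*$, Grassmannians and reduced closures commute with
smooth base change.

For (b), take $x\in U_b$, with stabilizer $G$. \'Etale locally on $U$ we have
$\cU=[Y/G]$, where $Y$ is affine and smooth over $B$, and $G$ acts over $B$ and
fixes $x$. Put $V=T_xY_b$. Choose an equivariant map $Y\to V$ which sends $x$ to
$0$ and induces the identity on $T_xY_b$. Then $Y\to V\times B$ is \'etale at $x$
and preserves its stabilizer. By Luna's fundamental lemma \cite{L}, after shrinking,
$\cU$ is the pull-back of $[V/G]\times B$ along an \'etale map of coarse spaces. We
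may also assume that $\cE$ comes from the representation $\cE_x$.

Thus $\tU_\Gamma$ is \'etale locally the product of $B$ with the modification
attached to $([V/G],\cE_x)$. Hence $b^![\tU_\Gamma]$ is the fundamental cycle of
the modification attached to $(\cU_b,\cE_b)$. It remains to note that $b^!$
commutes with localized Chern classes and with proper push-forward.
\end{proof}

\begin{lemma}\label{generic}
Let $P$ be a finite-dimensional vector space with a linear map to $H^0(\cU,\cE)$
whose image generates $\pi_*\cE$. Let $Z\subset U\times P$ be the reduced closure of
$$Z^\circ=\{(x,p):x\in U_\Gamma,\ s(x)+p(x)=0\}.$$
Then $[\cU,\cE,s]_\Gamma=0_P^![Z]$, where $0_P$ is the inclusion of the origin
in $P$.
\end{lemma}

\begin{proof}
The space $P$ generates $\tE$. So the zero scheme $\widetilde Z$ of
$\tilde s+\tilde p$ on $\tU_\Gamma\times P$ is an affine bundle over $\tU_\Gamma$.
It is reduced, and its fundamental cycle is the localized top Chern class of this
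section. By the commutativity of Gysin maps, $0_P^![\widetilde Z]$ is the localized
top Chern class of $\tilde s$. The map $\widetilde Z\to Z$ is proper, and it is an
isomorphism over $Z^\circ$, which is dense in both schemes. Pushing forward gives
the formula.
\end{proof}

\begin{theorem}\label{stable}
Let $\cU'$ be a smooth stack with affine coarse space. Let $s$ and $t$ be sections
of vector bundles $\cE$ and $\cF$ on $\cU'$. Assume that $t$ is transverse to zero,
with zero locus $\cU$. Then
$$[\cU',\cE\oplus\cF,(s,t)]_\Gamma=[\cU,\cE|_\cU,s|_\cU]_\Gamma .$$
\end{theorem}

\begin{proof}
Choose finite-dimensional spaces of sections $P$ and $Q$ generating $\pi_*\cE$ and
$\pi_*\cF$. Consider the zero locus of $t+q$ in $\cU'\times Q$. The set of its
points at which $t+q$ is not transverse to zero along $\cU'$ is closed, and does
not meet $q=0$. Remove the image of this set from $U'\times Q$; this has no effect
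on $0_Q^!$. What remains of the zero locus is a stack $\cW$, smooth over $Q$, whose
fibre over $0$ is $\cU$. By exactness of $\pi_*$, the space $P$ generates
$\pi_*(\cE|_\cW)$.

Apply Lemma \ref{generic} to $(\cU',\cE\oplus\cF,(s,t))$ with the space
$P\oplus Q$, and to $(\cW,\cE|_\cW,s)$ with the space $P$. Over the open set that
we have kept, the set $Z^\circ$ is in both cases
$$\{(x,p,q):x\in U'_\Gamma,\ s(x)+p(x)=0,\ t(x)+q(x)=0\}.$$
Therefore
$$[\cU',\cE\oplus\cF,(s,t)]_\Gamma=0_Q^!\,0_P^![Z]=0_Q^![\cW,\cE|_\cW,s]_\Gamma ,$$
and Lemma \ref{basechange}(b) finishes the proof.
\end{proof}

\section{Integral virtual classes}\label{obstruction}

\subsection{}\label{affine}
Following \cite{K}, we call a stack \emph{quasi-projective} if its coarse space is
quasi-projective and it is a quotient stack. The second condition means that it
has a vector bundle on whose fibres the stabilizers act faithfully. If moreover
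the coarse space is affine, we call the stack \emph{affine}. In that case the frame
bundle is an affine scheme, by Serre's criterion, and the stack is $[\Spec A/G]$
with $G=\mathrm{GL}_N$. On an affine stack, every coherent sheaf is a quotient of a
vector bundle, and vector bundles are projective objects.

Let $\cX\subset\cU$ be a closed substack of an affine stack. A
\emph{neighbourhood} of $\cX$ is a stack $\cU\times_UU'$, where $U'$ is affine and
$U'\to U$ is \'etale and is an isomorphism over $X$. Every open set containing $X$
contains a principal open set containing $X$, and so contains a neighbourhood. By
Lemma \ref{basechange}(a), passing to a neighbourhood of the zero locus does not
change a Nash class. We use two standard facts.

First, \emph{a vector bundle $\cN$ on $\cX$ extends to a neighbourhood.} Indeed,
$\cN$ is the image of an idempotent of $\cF|_\cX$, for some bundle $\cF$ on $\cU$.
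Lift the idempotent to an endomorphism of $\cF$. On each connected component of
$X$, the characteristic polynomial of the lift is $T^i(T-1)^j$. This coprime
factorization lifts to a neighbourhood, and there it splits $\cF$ as required.

Second, \emph{an affine stack $\cX=[\Spec A/G]$ is closed in a smooth affine
stack.} Embed $\Spec A$ in a representation $V$. The orbits in $\Spec A$ have finite
stabilizers, so they are all closed, and they lie in the stable locus of $V$.
Choose an invariant function $f$ which is $1$ on $\Spec A$ and $0$ off the stable
locus. Then $[V_f/G]$ is a smooth affine stack containing $\cX$.

\subsection{}
Write $L_\cX$ for the cotangent complex truncated to degrees $-1$ and $0$. A perfect
obstruction theory is a morphism $\phi:E^\bullet\to L_\cX$, where $E^\bullet$ is
perfect of amplitude $[-1,0]$, such that $h^0(\phi)$ is bijective and $h^{-1}(\phi)$
is surjective \cite{BF}. If $\cX$ has ideal $I$ in a smooth stack $\cU$, and
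$\Omega=\Omega_\cU|_\cX$, then $L_\cX=[I/I^2\to\Omega]$. If $\cX$ is the zero locus
of a section $s$ of $\cE$, we get the obstruction theory
\begin{equation}\label{standard}
(s,\mathrm{id}):[\cE^\vee|_\cX\to\Omega]\longrightarrow[I/I^2\to\Omega].
\end{equation}

\begin{defin}
A \emph{presentation} of $(\cX,\phi)$ is a triple $(\cU,\cE,s)$, where $\cU$ is a
smooth affine stack, $\cX$ is the zero locus of $s$, and \eqref{standard} is
isomorphic to $\phi$.
\end{defin}

\begin{lemma}\label{present}
Let $\cX$ be closed in a smooth affine stack $\cU$, and let $\phi$ be a perfect
obstruction theory on $\cX$. Then $(\cX,\phi)$ has a presentation on a
neighbourhood of $\cX$ in $\cU$. Any two such presentations become isomorphic on
a further neighbourhood.
\end{lemma}

\begin{proof}
Since $\Omega$ is projective and $h^0(\phi)$ is bijective, the map
$\Omega\to L_\cX$ lifts to $E^\bullet$. The cone of the lift is $\cN^\vee[1]$ for a
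vector bundle $\cN$, so that $E^\bullet\cong[\cN^\vee\to\Omega]$. By projectivity,
$\phi$ is given by a map of complexes. After a homotopy this map is
$(\sigma,\mathrm{id})$, and then $\sigma:\cN^\vee\to I/I^2$ is surjective. Extend
$\cN$ to a bundle $\cE$ on a neighbourhood, and lift $\sigma$ to
$s:\cE^\vee\to I$. By Nakayama's lemma, $s$ generates $I$ near $\cX$. This proves
existence.

Let $(\cE,s)$ and $(\cE',s')$ be two presentations on the same neighbourhood. An
isomorphism of their obstruction theories is given by a map of complexes
$(\alpha,\beta)$ such that $(s'\alpha,\beta)$ is homotopic to $(s,\mathrm{id})$. The
homotopy $\Omega\to I/I^2$ lifts to $\cE'^\vee|_\cX$. Changing $(\alpha,\beta)$ by
this lift, we get $\beta=\mathrm{id}$ and $s'\alpha=s$ in $I/I^2$. As
$(\alpha,\mathrm{id})$ is a quasi-isomorphism, $\alpha$ is invertible.

Extend $\alpha$ to a map $\cE^\vee\to\cE'^\vee$. The difference $s'\alpha-s$ has
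values in $I^2=s'(I\cE'^\vee)$. We can therefore correct $\alpha$ by a map
$\cE^\vee\to I\cE'^\vee$ so that $s'\alpha=s$ exactly. The corrected map is
invertible near $\cX$.
\end{proof}

\begin{theorem}\label{independent}
All presentations of $(\cX,\phi)$ have the same Nash classes.
\end{theorem}

\begin{proof}
By Lemma \ref{present}, the classes depend at most on the embedding
$\cX\subset\cU$.

Consider first closed embeddings $\cX\subset\cU\subset\cU'$, with $\cU$ and $\cU'$
smooth and affine. Let $\cN$ be the bundle attached above to $\cX\subset\cU$. On a
neighbourhood of $\cX$ in $\cU'$, extend $\cN$ to a bundle $\cE$, and extend
$N_{\cU/\cU'}|_\cX$ to a bundle $\cF$. Lift the map from $\cF^\vee$ onto
$N_{\cU/\cU'}^\vee|_\cX$ to a map $t$ into the ideal of $\cU$. Near $\cX$, the
section $t$ is transverse to zero and has zero locus $\cU$. Construct $s$ on $\cU$
as in Lemma \ref{present}, and extend it to $\cU'$. Then
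$(\cU',\cE\oplus\cF,(s,t))$ is also a presentation. By Theorem \ref{stable}, the
two embeddings give the same classes.

Now let $\cX\subset\cU_1$ and $\cX\subset\cU_2$ be arbitrary. Take a faithful bundle
on $\cU_2$, and extend its restriction to $\cX$ to a neighbourhood in $\cU_1$. The
extension is faithful after shrinking. We may thus write $\cU_i=[Y_i/G]$ with the
same $G=\mathrm{GL}_N$, and $\cX=[Y/G]$ with $Y$ closed in both affine schemes
$Y_i$. Embed $Y_i$ in a representation $V_i$. As $G$ is linearly reductive, the map
$Y\to V_2$ extends equivariantly to $Y_1$, and $Y\to V_1$ extends equivariantly to
$Y_2$. We obtain embeddings of $Y_1$ and $Y_2$ in $V=V_1\oplus V_2$ which agree on
$Y$. With $f$ as in \S\ref{affine}, neighbourhoods of $\cX$ in $\cU_1$ and in
$\cU_2$ are both closed in $[V_f/G]$. The first case applies to each of them.
\end{proof}

For $\cX$ affine, we denote the common value by $[\cX]_\Gamma$.

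\subsection{}\label{global}
Let now $\cX$ be quasi-projective. By Jouanolou's device \cite{J}, there is a
torsor $p:J\to X$ under a vector bundle such that $J$ is affine. The pull-back
$p^*:A_*(X)\to A_*(J)$ is bijective, and $\cX_J=\cX\times_XJ$ is an affine stack.

The bundle $\Omega_p$ is projective on $\cX_J$, so the map
$L_{\cX_J}\to\Omega_p$ has a section. This gives a perfect obstruction theory
$$\phi_J:p^*E^\bullet\oplus\Omega_p\longrightarrow L_{\cX_J}.$$
Two sections differ by a map $\Omega_p\to p^*L_\cX$, which lifts to
$p^*E^\bullet$. Hence $\phi_J$ is unique up to isomorphism.

\begin{defin}\label{def}
The class $[\cX]_\Gamma\in A_*(X)$ is defined by
$p^*[\cX]_\Gamma=[\cX_J]_\Gamma$.
\end{defin}

If $\cX$ is already affine, this agrees with the previous definition. Indeed, $J$
is then a vector bundle on $X$, and it extends to the coarse space of a
neighbourhood in a presentation. Pulling back to the extended bundle gives a
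presentation of $(\cX_J,\phi_J)$, and Lemma \ref{basechange}(a) applies. In
general, given two torsors $J$ and $J'$, apply this observation to the two
projections of $J\times_XJ'$. It follows that Definition \ref{def} does not depend
on $J$.

\begin{proof}[Proof of Theorem \ref{virtual}, parts (1) and (2)]
Take a presentation of $\cX_J$. Over the locus with trivial stabilizers,
$(\tU_{\{1\}},\tE,\tilde s)$ is $(\cU,\cE,s)$. So the Nash class restricts to the
localized top Chern class of $s$. This is the virtual class of $\phi_J$, which is
the pull-back of the virtual class of $\phi$. This proves (1).

For (2), embed $\cX_J$ in a smooth affine stack $\cU$, and hence in $\cU\times B$.
Repeat the existence part of Lemma \ref{present} with differentials relative to
$B$. We obtain a section of a bundle on a neighbourhood, which is smooth over $B$.
Its restriction over each $b$ is a presentation of the fibre $(\cX_J)_b$ with its
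induced obstruction theory. Apply Lemma \ref{basechange}(b), and use that $b^!$
commutes with $p^*$.
\end{proof}

\section{The classes of Fukaya, Ono and Parker}\label{fop}

From now on $k=\Cbb$, and homology has integer coefficients. Let $\cU$ be an
effective complex orbifold, and let $\cE$ be a holomorphic vector bundle on it.
The local models are again linear, so the construction of \S\ref{construction}
applies. As the zero sets that we consider are compact, we may shrink $\cU$ and
assume that the stabilizers have bounded order.

\subsection{}\label{recall}
We state what we use from \cite{BX}. The auxiliary choice in that construction is
a \emph{straightening}. It consists of a Riemannian metric on $\cU$ and a connection
on $\cE$, with the following properties near every fixed locus $F$ in an orbifold
chart. The normal exponential map identifies the metric with the bundle metric on
the normal bundle $N$, which is built from a metric on $F$ and a metric and
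compatible connection on $N$. Parallel transport along normal geodesics identifies
the connection on $\cE$ with the pull-back of its restriction to $F$.

Let $x$ have stabilizer $G$. After local trivializations along the fixed locus, a
straightening identifies a chart at $x$ with a neighbourhood of $(0,0)$ in
$B\times V$, and identifies $\cE$ with the trivial bundle with fibre $W$. Here $B$
is a ball with trivial action, $V$ and $W$ are complex representations, and
$V^G=0$. Write $W=W^G\oplus W'$, and put
$$P=W^G\oplus\mathrm{Poly}^G_{\le d}(V,W'),\qquad
Z=\{(v,p)\in V\times P:p(v)=0\}.$$
The degree $d$ is taken so large that $P$ generates the module of equivariant
polynomial maps $V\to W$. For a subgroup $H\subset G$, let
$$V_H=\{v\in V:G_v=H\},\qquad Z_H=Z\cap(V_H\times P).$$
The variety $Z$ has a canonical complex algebraic Whitney stratification in which
each $Z_H$ is a union of strata.

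A smooth section is \emph{normally complex} if in each of these charts it has the
form
$$s(b,v)=f(b,v)(v),$$
with $f:B\times V\to P$ smooth and invariant. It is \emph{FOP transverse} if
moreover the map $\Phi(b,v)=(v,f(b,v))$ is transverse to all strata of $Z$.

Bai and Xu prove that a continuous section $s$ with compact zero set can be
uniformly approximated, near that set, by FOP transverse sections $s'$. The set
$s'^{-1}(0)\cap U_\Gamma$ is then an oriented manifold whose closure adds only
strata of codimension at least two. Its fundamental class in $H_*(U)$ is independent
of the close approximation $s'$ and of the straightening. This class is
$\FOP_\Gamma(\cU,\cE,s)$. In \cite{BX} it is further split according to the
representations of $\Gamma$ that occur. Our proof treats each component of
$U_\Gamma$ separately, so it applies to these summands as well.

\subsection{}
Exponential maps are not holomorphic in general. Our first task is to choose a
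straightening which respects the complex structure in the normal directions.

\begin{lemma}\label{straight}
There is a straightening for which the normal exponential maps, and the
trivializations of $\cE$ by parallel transport, are holomorphic on each normal
fibre.
\end{lemma}

\begin{proof}
Suppose first that the required properties hold near $x$ for the fixed locus of
$G=G_x$. Then they hold near $x$ for the fixed locus of every subgroup $H$. Indeed,
write $N=N^H\oplus N'$. The fixed locus of $H$ is $N^H$, and the bundle metric on
$N$ is the bundle metric on the pull-back of $N'$ to $N^H$. The normal fibres of
$N^H$ are complex affine subspaces of the fibres of $N$, and the connection on $\cE$
is trivial along these fibres.

We now argue by decreasing induction on the order of the stabilizer. Suppose that
the data have been constructed near the closed set $Y$ where the order exceeds $n$.
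Let $S$ be the locus where it equals $n$. For $x\in S$, let $N_x\subset T_x\cU$ be
the invariant complement of the fixed subspace. We seek equivariant holomorphic
germs, depending smoothly on $x$,
$$\tau_x:(N_x,0)\to(\cU,x),\qquad \theta_x(v):\cE_x\to\cE_{\tau_x(v)},$$
such that $d\tau_x(0)$ is the inclusion and $\theta_x(0)$ is the identity. They are
already given near $Y$, and they exist locally everywhere on $S$.

To patch them, consider equivariant holomorphic germs
$\lambda_x:(\cU,x)\to(T_x\cU,0)$ whose derivative is the identity. They form a
convex set, so a partition of unity on $S$ gives a smooth family of them. The
conditions on $\lambda_x\circ\tau_x$ are convex. Once $\tau_x$ is fixed, so are the
conditions on $\theta_x$. Partitions of unity on $S$ therefore extend $\tau$ and
$\theta$ from a smaller neighbourhood of $Y$ to all of $S$. The cut-off functions
depend only on $x$, so the germs remain holomorphic.

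Extend in the same way the metric on $S$, the Hermitian metric and unitary
connection on $N$, and the connection on $\cE|_S$. Use $\tau$ and $\theta$ to
transport the bundle metric and the pulled back connection to a thin neighbourhood
of $S$. Their normal exponential map is $\tau$, their parallel transport is
$\theta$, and they agree with the earlier data near $Y$. So the data are now defined
near $Y\cup S$, which completes the induction.
\end{proof}

We fix such a straightening. Call a smooth section of $\cE$ \emph{admissible} if,
locally on $U$, it is a finite sum $\sum f_iq_i$, where the $f_i$ are smooth
invariant functions and the $q_i$ are holomorphic invariant sections.

\begin{lemma}\label{generate}
Near the centre of a chart $B\times V$ as in \S\ref{recall}, the admissible sections
are exactly the combinations of elements of $P$ with smooth invariant
coefficients. In particular, normally complex sections are admissible.
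\end{lemma}

\begin{proof}
Let $q_1,\dots,q_m$ be minimal homogeneous generators of the module of equivariant
polynomial maps $V\to W$. We first show that a smooth equivariant map $F(b,v)$ to
$W$, holomorphic in $v$, can be written near the origin as
$$F=\sum_j f_j\,q_j ,$$
with $f_j(b,v)$ smooth, invariant and holomorphic in $v$.

Choose a homogeneous system of parameters $u=(u_1,\dots,u_n)$ in $\Cbb[V]^G$, and a
basis $(m_l)$ of $\Cbb[V]$ over $\Cbb[u]$. Let $(w_a)$ be a basis of $W$, and let
$\Delta$ be a small polydisc. A holomorphic map $u^{-1}(\Delta)\to W$ is uniquely a
sum $\sum F_{la}(u)\,m_lw_a$. By the open mapping theorem, the $F_{la}$ depend
continuously and linearly on the map. For $F(b,\cdot)$ they are therefore smooth in
$b$. Averaging over $G$ replaces each $m_lw_a$ by an equivariant polynomial map, and
gives the required expression.

Now take a holomorphic linear chart $\Cbb^c\times V$ at the same point, with an
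equivariant holomorphic trivialization of $\cE$. In this chart the $q_i$ generate
the holomorphic invariant sections. By Lemma \ref{straight}, these generators become,
in the chart $B\times V$, maps $F_i(b,v)$ which are holomorphic in $v$. Hence
$F_i=\sum f_{ij}q_j$ as above.

For $b=0$ we have $F_i(0,v)=g(v)\,q_i(w(v))$, where $w$ is an equivariant
biholomorphic germ of $V$ and $g$ is an equivariant invertible holomorphic matrix.
So the $F_i(0,\cdot)$ generate the module of equivariant holomorphic germs. By
minimality of the $q_j$, the matrix $(f_{ij})$ is invertible at the origin, and hence
near it. Thus the $F_i$ and the $q_j$ span the same module over the smooth invariant
functions.
\end{proof}

\subsection{}
An admissible section $s=\sum f_iq_i$ has a continuous lift
$\tilde s=\sum f_i\tilde q_i$ to $\tE$. The lift does not depend on the expression,
since it equals $s$ on the dense set $U_\Gamma$. The proof of \eqref{zeros} applies
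to it. If $s$ has compact zero set, then so does $\tilde s$, and we put
$$e_\Gamma(s)=\nu_*\bigl(e(\tE,\tilde s)\cap[\tU_\Gamma]\bigr)\in H_*(U).$$
For algebraic data, this is the homology class of the Nash class
\cite[\S19.2]{F}. Theorem \ref{main} is therefore contained in the following
statement.

\begin{theorem}\label{compare}
If $s$ is admissible and has compact zero set, then
$\FOP_\Gamma(\cU,\cE,s)=e_\Gamma(s)$.
\end{theorem}

\begin{proof}
Shrink $\cU$ around the zero set, and choose an FOP transverse approximation $s'$
with $|s'-s|<|s|$ outside a compact set. By Lemma \ref{generate}, the sections
$(1-t)s+ts'$, $0\le t\le1$, are admissible. Their lifts form a homotopy whose zeros
stay in a compact set. Hence $e_\Gamma(s)=e_\Gamma(s')$, and we may assume that $s$
is FOP transverse.

Let $S$ be a component of $U_\Gamma$, with closure $\tS$ in $\tU_\Gamma$. Let $r$ be
the rank of $E_\Gamma$ on $S$, and put
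$$m=2(\dim_\Cbb S-r),\qquad C=\nu\bigl(\tilde s^{-1}(0)\cap\tS\bigr),\qquad
C^\circ=C\cap S .$$
The set $C$ is compact, and $C^\circ=s^{-1}(0)\cap S$ is open in it. We claim that
$C\smallsetminus C^\circ$ has real dimension at most $m-2$.

Work in a chart $B\times V$. By Lemma \ref{generate}, the elements of $P$ lift to
continuous sections of $\tE$ which span every fibre. So the kernels
$$K_y=\ker(P\to\tE_y)$$
form a continuous vector bundle on the part of $\tS$ above the chart. At a point
$(b,v)$ of $S$, this kernel is $\{p:p(v)=0\}$.

Let $y\in\tS$ be a zero of $\tilde s$ above $(b,v)$. This means that
$f(b,v)\in K_y$. Write $y$ as a limit of points of $S$, represented by
$(b_i,v_i)\to(b,v)$. We may assume that all the $v_i$ have the same stabilizer $H$.
By continuity of the kernels, $f(b,v)$ is a limit of elements $p_i\in P$ with
$p_i(v_i)=0$. Thus
$$\Phi(b,v)\in\overline{Z_H}.$$
If $(b,v)$ is not in $S$, its stabilizer is larger than $H$, and so $\Phi(b,v)$
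lies in $\overline{Z_H}\smallsetminus Z_H$.

The variety $Z_H$ is a subbundle of corank $r$ in $V_H\times P$. Its boundary
$\overline{Z_H}\smallsetminus Z_H$ is a union of strata of smaller complex dimension.
Since $\Phi$ is transverse to all strata, $\Phi^{-1}(Z_H)$ has real dimension $m$,
and the preimage of the boundary has real dimension at most $m-2$. This proves
the claim.

It follows that restriction in Borel--Moore homology,
$$H^{BM}_m(C)\longrightarrow H^{BM}_m(C^\circ),$$
is bijective. The contribution of $\tS$ to $e_\Gamma(s)$ comes from a class in
$H^{BM}_m(C)$. Over $S$, the map $\nu$ is an isomorphism, and $\tilde s$ is the
section $s|_S$ of $E_\Gamma$. This section is transverse to zero, because $\Phi$ is
transverse to $Z_H$. So our class restricts to the fundamental class of $C^\circ$.
It is therefore the unique extension of that fundamental class, and its image in
$H_m(U)$ is the contribution of $S$ to $\FOP_\Gamma$.
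\end{proof}

\subsection{}\label{chart}
Finally, let $\cX$ be as in Theorem \ref{virtual}, with $X$ closed in $\Pbb^N$. Let
$p:\mathbb J\to\Pbb^N$ be an affine torsor under a vector bundle $T$, and let $J$ be
its restriction to $X$. Choose a smooth section $\sigma$ of $\mathbb J\to\Pbb^N$.
Then
$$t(y)=y-\sigma(p(y))$$
is a smooth section of $p^*T$ which vanishes exactly on the image of $\sigma$.

Embed $\cX_J$ in a smooth affine stack $\cU_0$. By enlarging the representation in
\S\ref{affine}, we may take $\cU_0$ effective. Let $(\cU,\cE,s)$ be a presentation
of $(\cX_J,\phi_J)$ on a neighbourhood of $\cX_J$ in $\cU_0\times\mathbb J$. Pull back
$T$ and $t$ to $\cU$. The triple
$$(\cU,\ \cE\oplus T,\ (s,t))$$
has compact zero locus $\sigma(\cX)\cong\cX$, and its virtual tangent bundle is
$(E^\bullet)^\vee$. This is the smooth global chart associated with the obstruction
theory.

\begin{proof}[Proof of Theorem \ref{virtual}, part (3)]
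The bundle $T$ comes from the coarse space. Hence the section $(s,t)$ is admissible.
Moreover, the modification attached to $\cE\oplus T$ is the one attached to $\cE$,
with Nash bundle $\tE\oplus T$. Apply Theorem \ref{compare}, the multiplicativity of
localized Euler classes, and the projection formula. They show that the class
$\FOP_\Gamma$ of the chart is the image in $H_*(U)$ of
$$e(T,t)\cap[\cU,\cE,s]_\Gamma=e(T,t)\cap p^*[\cX]_\Gamma .$$
The section $\sigma$ identifies $J$ with the vector bundle $T|_X$, and under this
identification $e(T,t)$ is the Thom class. The right-hand side is therefore
$\sigma_*[\cX]_\Gamma$.
\end{proof}

\end{document}
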